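\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wo}{W_0^{1,\overrightarrow{p}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname*{osc}}

\begin{document}

\title{Uniqueness for anisotropic elliptic equations with arbitrary measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for
$$-\sum_{j=1}^N\partial_j\big(|\partial_ju|^{p_j-2}\partial_ju\big)=\mu$$
on a bounded open set $\Omega\subset\R^N$ has exactly one renormalized solution for every finite signed Radon measure $\mu$. In particular, $\mu$ may charge sets of zero capacity. We assume that the harmonic mean $p$ of the exponents is less than $N$, that $\max_jp_j<p(N-1)/(N-p)$, and that at most one exponent exceeds $2$. In the plane the last two conditions are automatic. The operator is not homogeneous and has no strong maximum principle. The proof rests on a blow-up in boxes adapted to the measure, a logarithmic estimate for the difference of two solutions, and reflections in coordinate hyperplanes.
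\end{abstract}

\maketitle

\section{Introduction and main results}

Brandolini and C\^irstea \cite{BC} obtained solutions for a large class of Dirichlet problems with data in $L^1$. Their model operator is
$$\mathcal Au=-\sum_{j=1}^N\partial_j\big(|\partial_ju|^{p_j-2}\partial_ju\big).$$
Behind such existence theorems lies a more basic question: is the equation $\mathcal Au=\mu$ well posed for rough data? For data in $L^1$ there is a notion of solution that exists and is unique. For a general measure one can construct solutions by approximation, but different approximations might lead to different limits. In this paper we show that they do not, provided that at most one of the $p_j$ is larger than $2$.

Let $\Omega\subset\R^N$ $(N\ge2)$ be bounded and open; its boundary is arbitrary. With $p:=N/\sum_j(1/p_j)$, we assume throughout that
\begin{equation}\label{H1}
1<p_1\le\dots\le p_N,\qquad p<N,\qquad p_N<p_*:=\frac{p(N-1)}{N-p}.
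\end{equation}
This is the usual range for anisotropic equations with measure data \cite{BGM,CV}. For uniqueness we also require
\begin{equation}\label{H2}
p_{N-1}\le2 .
\end{equation}
Two cases will be treated separately.

\smallskip
{\bf Case 1:} $p_N\le2$, so that no direction is degenerate.

{\bf Case 2:} $p_N>2$, so that the direction $x_N$ is degenerate.
\smallskip

\noindent Our model problem is
\begin{equation}\label{P}
\mathcal Au=\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Solutions are understood in the renormalized sense of Dal Maso, Murat, Orsina and Prignet \cite{DMOP}, recalled in Definition~\ref{def}.

\begin{theorem}\label{main}
Let \eqref{H1} and \eqref{H2} hold. For every finite signed Radon measure $\mu$ on $\Omega$, problem \eqref{P} has exactly one renormalized solution.
\end{theorem}

For $N=2$, the inequality $p<2$ implies both $p_2<p_*$ and \eqref{H2}. Thus Theorem~\ref{main} covers \emph{all} pairs of exponents with $p<N$ in the plane. It also applies to the operator of Giaquinta \cite{G} and Marcellini \cite{M},
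$$-\sum_{j=1}^{N-1}\partial_j^2u-\partial_N\big(|\partial_Nu|^{r-2}\partial_Nu\big),$$
for every $r>1$ if $N=3$, and for $1<r<2(N-2)/(N-3)$ if $N\ge4$. We have not been able to remove \eqref{H2}: our argument does not decide uniqueness when two or more exponents exceed $2$.

\subsection{A brief history of the problem}
We start with the isotropic case. Boccardo and Gallou\"et \cite{BG} constructed distributional solutions of Leray--Lions equations with measure data. Such solutions need not be unique, even for linear equations \cite{S}. Entropy solutions restore uniqueness for data in $L^1$ \cite{B6} and for measures that vanish on sets of zero capacity \cite{BGO}. For general measures, existence and stability of renormalized solutions were proved in \cite{DMOP}. Uniqueness was left open there, and was obtained only for two solutions already known to be close to each other near the concentrated part of the datum. Uniqueness has long been known for $p=2$, for $p=N$ \cite{GIS,DHM}, and for the $p$-Laplacian with a Dirac mass \cite{KV}; see \cite{Car} for a recent result on fundamental solutions in Carnot groups. An account of the problem is given in \cite{PV}.

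For unequal exponents, Boccardo, Gallou\"et and Marcellini \cite{BGM} proved existence for measure data under \eqref{H1} and a lower bound on the $p_j$. C\^irstea and V\'etois \cite{CV} constructed and estimated fundamental solutions. For fully anisotropic operators, \cite{ACCZ} gives existence for measures and uniqueness for $L^1$ data. We know of no earlier uniqueness theorem for \eqref{P} with unequal exponents that allows arbitrary measures. Two isotropic tools are missing here. Multiples of solutions are not solutions, and the strong maximum principle fails \cite{V}. The second obstacle is also pointed out in \cite{BC}.

\subsection{Our general problem}
For $\xi,\xi'\in\R^N$, set
$$A(\xi):=\big(|\xi_j|^{p_j-2}\xi_j\big)_{1\le j\le N},\quad E(\xi):=A(\xi)\cdot\xi,\quad D(\xi,\xi'):=(A(\xi)-A(\xi'))\cdot(\xi-\xi').$$
We abbreviate $A_u=A(\nabla u)$, $E_u=E(\nabla u)$ and $D_{u,v}=D(\nabla u,\nabla v)$. As usual, $T_k$ is the truncation at height $k$, gradients are defined through truncations, and $\Wo(\Omega)$ is the closure of $C_c^\infty(\Omega)$ for the norm $\sum_j\|\partial_ju\|_{L^{p_j}}$.

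The capacity of a compact set $K$ is
$$\cp K:=\inf\Big\{\int E_\psi\,dx:\ \psi\in C_c^\infty(\R^N),\ \psi\ge1\text{ on }K\Big\},$$
and it is extended to all sets in the usual way. A measure is \emph{diffuse} if it vanishes on sets of zero capacity. Every finite measure splits uniquely as $\mu=\mu_0+\mu_s$, where $\mu_0$ is diffuse and $\mu_s=\mu_s^+-\mu_s^-$ is concentrated on a set of zero capacity.

We use the following standard facts, whose proofs for $W_0^{1,p}$ (see \cite{BGO,DMOP,HKM}) apply without change. Functions in $\Wo$ have quasi-continuous representatives, which we always choose. A convergent sequence has a subsequence converging quasi-everywhere (q.e.). A finite measure that belongs to the dual of $\Wo$ is diffuse, and it acts on bounded functions by integration. Every finite diffuse measure is a limit in total variation of such measures.

\begin{defi}\label{def}
A measurable function $u:\Omega\to\R$ is a \emph{renormalized solution} of \eqref{P} if:
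\begin{itemize}
\item[(i)] $T_k(u)\in\Wo(\Omega)$ for every $k>0$;
\item[(ii)] $\int_\Omega A_u\cdot\nabla\varphi\,dx=\int_\Omega\varphi\,d\mu_0$ for every bounded $\varphi\in\Wo(\Omega)$ that vanishes a.e.\ on $\{|u|>k\}$ for some $k$;
\item[(iii)] $l^{-1}\one_{\{l<\pm u<2l\}}E_u\,dx\to\mu_s^\pm$ narrowly as $l\to\infty$.
\end{itemize}
\end{defi}

Our uniqueness result allows an absorption term, such as the term $|u|^{m-2}u$ in \cite{BC}. Let $\Phi(x,t)$ be a Carath\'eodory function that is non-decreasing in $t$. We say that $u$ solves
\begin{equation}\label{PG}
\mathcal Au+\Phi(x,u)=\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
if $\Phi(x,u)\in L^1(\Omega)$ and $u$ is a renormalized solution of \eqref{P} with datum $\mu-\Phi(x,u)$.

\begin{theorem}\label{kato}
Let \eqref{H1} and \eqref{H2} hold. Let $u$ and $v$ solve \eqref{PG} with data $\mu$ and $\mu'$, where $\mu_s=\mu_s'$. Then, for every $k>0$,
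\begin{equation}\label{K}
\int_{\{0<u-v<k\}}D_{u,v}\,dx+\int_\Omega T_k((u-v)^+)\big(\Phi(x,u)-\Phi(x,v)\big)dx\le\int_\Omega T_k((u-v)^+)\,d(\mu_0-\mu_0').
\end{equation}
If also $\mu_0\le\mu_0'$, then $u\le v$. In particular, \eqref{PG} has at most one solution.
\end{theorem}

Existence is obtained by the method of \cite{DMOP,Ma}. We give the short proof, since we have no reference for unequal exponents.

\begin{theorem}\label{exist}
Let \eqref{H1} hold. Let $\mu_n=\mu_{0,n}+\alpha_n-\beta_n$, where the finite measures $\mu_{0,n}$ lie in the dual of $\Wo(\Omega)$ and tend to $\mu_0$ in total variation, while $0\le\alpha_n,\beta_n\in L^\infty(\Omega)$ tend narrowly to $\mu_s^+$ and $\mu_s^-$. Let $u_n\in\Wo(\Omega)$ solve $\mathcal Au_n=\mu_n$. Then a subsequence of $\{u_n\}$ converges a.e.\ to a renormalized solution $u$ of \eqref{P}, and $A_{u_n}\to A_u$ in $L^1(\Omega)$ along it.
\end{theorem}

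Such approximations always exist, so Theorem~\ref{main} follows from Theorems~\ref{kato} and~\ref{exist}. Under \eqref{H2}, all of them therefore converge to the same limit.

\subsection{Notation}
We put $s:=\sum_j1/p_j>1$ and $q:=p_*-1$, so that
$$p_*=\frac{N-1}{s-1},\qquad q=\frac{N-s}{s-1}>p_N-1.$$
We write $Q_R=(-R,R)^N$ and $h_k(t):=1-T_k((t-k)^+)/k$. Thus $h_k=1$ on $(-\infty,k]$ and $h_k=0$ on $[2k,\infty)$.

The space $X$ consists of the bounded, compactly supported $\varphi\in W^{1,1}(\R^N)$ with $\partial_j\varphi\in L^{p_j}$ for all $j$. The class $\mathcal T$ consists of the a.e.\ finite functions $z$ with $\partial_jT_k(z)\in L^{p_j}_{\rm loc}$ for all $j$ and $k$. Weak solutions and supersolutions refer to $\mathcal Az=0$; they are locally bounded and belong to $\mathcal T$. Integrals without a domain are taken over $\R^N$, and we often omit $dx$. The constant $C$ may change from line to line.

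\subsection{Strategy for the proof of Theorem~\ref{kato}}
Testing the two equations with a function of $u-v$ gives \eqref{K} up to a term at infinite height. This term is the mass of a \emph{defect measure} $F$, which is dominated by $C|\mu_s|$. We show that $F\le0$.

If this fails, we blow up in boxes in which the measure and the two fluxes have their natural size. In the limit we find functions $U,V$ with $\mathcal AU=\mathcal AV=\nu_\infty\ne0$, and a function $\chi$ that separates $\{U>V\}$ from $\{U<V\}$. They satisfy
$$-\dv\big(\chi\,(A_U-A_V)\big)\ge f_0\,\nu_\infty\quad\text{for some }f_0>0 .$$
Since $A_U-A_V$ is divergence free, $\chi$ cannot be constant. On the other hand, a logarithmic estimate shows that $\chi$ has zero energy for the linearized operator. Hence $\partial_j\chi=0$ whenever $p_j\le2$, and this settles Case~1. In Case~2, $\chi$ must jump across a hyperplane $\{x_N=c\}$, so $U$ sends more flux to one side of it than $V$ does. We exclude this by comparing $U$ and $V$ with their mirror images.

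Logarithmic test functions go back to Moser; for strong comparison principles in the isotropic case see \cite{Da}. They cannot be localized in space here, because the linearized coefficients need not be integrable when $p_j<2$. We localize in the values of $u$ instead. For this we need the blow-up limits to be positive. We prove positivity by Aleksandrov's reflection method, using $p_N<p_*$.

\subsection{Structure of the paper}
Section~\ref{s2} introduces the defect measure and states Proposition~\ref{key}, the heart of the paper. Section~\ref{s3} deduces Theorem~\ref{kato} from it and proves Theorem~\ref{exist}. Section~\ref{s4} contains a positivity lemma and a Liouville theorem. Proposition~\ref{key} is proved in Section~\ref{s5}. The Appendix collects a priori estimates and a compactness lemma, which are variants of known arguments.

\section{The defect measure}\label{s2}

\subsection{A class of non-negative functions}
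Let $\nu,\gamma\ge0$ be finite measures on $\R^N$, with $\gamma$ diffuse. We write $u\in\K(\nu,\gamma)$ if $u:\R^N\to[0,\infty)$ has bounded support, $T_k(u)\in X$ for all $k$, and
\begin{gather}
\Big|\int A_u\cdot\nabla\varphi\Big|\le\int|\varphi|\,d\gamma\quad\text{if $\varphi\in X$ vanishes a.e.\ on $\{u>k\}$ for some $k$},\label{K1}\\
l^{-1}\one_{\{l<u<2l\}}E_u\,dx\to\nu\quad\text{narrowly as }l\to\infty.\label{K2}
\end{gather}
Taking $\varphi=T_k(u)h_l(u)$ and letting $l\to\infty$, we get
\begin{equation}\label{en}
\int_{\{u<k\}}E_u\le k\,(\nu+\gamma)(\R^N).
\end{equation}
Hence $A_u\in L^1$ by Lemma~\ref{glob}. Also $u$ is finite q.e., because the energy of $T_k(u)/k$ tends to $0$ as $k\to\infty$. Summing \eqref{K2} over dyadic layers gives
\begin{equation}\label{two}
l^{-1}\one_{\{u<2l\}}E_u\,dx\to2\nu\quad\text{narrowly as }l\to\infty .
\end{equation}

Let $0\le\zeta\in C_c^\infty(\R^N)$, and let $S$ be Lipschitz with $S'$ compactly supported. The choice $\varphi=S(u)h_l(u)\zeta$ yields
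\begin{equation}\label{ren}
\Big|\int A_u\cdot\nabla(S(u)\zeta)-S(\infty)\int\zeta\,d\nu\Big|\le\|S\|_\infty\int\zeta\,d\gamma .
\end{equation}
For $a<b$, we apply this to $S(t)=T_{b-a}((t-a)^+)/(b-a)$ and to $1-S$, and obtain
\begin{align}
\frac1{b-a}\int_{\{a<u<b\}}E_u\,\zeta&\le\int_{\{u>a\}}|A_u||\nabla\zeta|+\int\zeta\,d(\nu+\gamma),\label{C+}\\
\frac1{b-a}\int_{\{a<u<b\}}E_u\,\zeta&\le\int_{\{u<b\}}|A_u||\nabla\zeta|+\int\zeta\,d\gamma.\label{C-}
\end{align}

\begin{lemma}\label{pm}
Let $u$ be a renormalized solution of \eqref{P}, extended by zero. Then $u^\pm\in\K(\mu_s^\pm,\gamma^\pm)$ for diffuse measures $\gamma^\pm$ of mass at most $2|\mu|(\Omega)$.
\end{lemma}

\begin{proof}
It suffices to treat $u^+$. Put $\theta_\eps=T_\eps(u^+)/\eps$ and $e_\eps=\eps^{-1}\one_{\{0<u<\eps\}}E_u\,dx$. Testing with $\theta_\eps h_l(u)$ shows that $e_\eps$ has mass at most $|\mu|(\Omega)$. Let $e_0$ be a weak$^*$ limit point of $e_\eps$ as $\eps\to0$. Testing with $\theta_\eps h_k(u)\zeta$, where $\zeta\in C_c^\infty(\R^N)$, we find in the limit
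$$\int h_k(u)A_{u^+}\cdot\nabla\zeta=-\int h_k'(u)E_u\,\zeta+\int_{\{u>0\}}h_k(u)\zeta\,d\mu_0-\int\zeta\,de_0 .$$
The right-hand side is a finite measure, and the left-hand side shows that it lies in the dual space. Thus $e_0$ is diffuse and the identity holds for all $\zeta\in X$. If $\zeta$ vanishes on $\{u>k\}$, it gives \eqref{K1} with $\gamma^+=|\mu_0|+e_0$. Property \eqref{K2} is (iii).
\end{proof}

\subsection{Scaling}\label{scal}
For $\kappa,\lambda>0$, set $r_j=\kappa\lambda^{-1/p_j}$ and
$$Q(\kappa,\lambda):=\prod_j(-r_j,r_j),\qquad m(\kappa,\lambda):=\kappa^{N-1}\lambda^{1-s}.$$
Note that $m(\kappa,\lambda)=\kappa^{-1}\lambda\prod_jr_j$. To \emph{rescale in the box} $Q=x+Q(\kappa,\lambda)$ means to pass from $u$ to
$$U(y)=\kappa^{-1}u(x_1+r_1y_1,\dots,x_N+r_Ny_N).$$
Measures are transported to the variable $y$ and divided by $m(\kappa,\lambda)$. Since $\partial_jU=\lambda^{-1/p_j}\partial_ju$, this operation preserves the equation and the classes $\K(\nu,\gamma)$. The box $x+Q(\kappa',\lambda')$ becomes $Q(\kappa'/\kappa,\lambda'/\lambda)$. The quantity
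$$G_u(Q):=\sum_j\frac1{r_j}\int_Q|\partial_ju|^{p_j-1}\,dx$$
scales like a measure, that is, $G_U(Q_1)=G_u(Q)/m(\kappa,\lambda)$.

\subsection{The flux at infinite height}
Let $u,v\in\K(\nu,\gamma)$, and write
$$w=u-v,\qquad J=A_u-A_v,\qquad D=D_{u,v},\qquad\mathcal E=E_u+E_v .$$
For a bounded Lipschitz function $g$ vanishing on $(-\infty,0]$, define
$$F_l^g:=l^{-1}\one_{\{l<u<2l\}}\,g(w)\,J\cdot\nabla u\,dx .$$
We have $|F_l^g|\le C\|g\|_\infty l^{-1}\one_{\{v<u<2l\}}\mathcal E\,dx$. By \eqref{two}, every weak$^*$ limit point of $|F^g_l|$ as $l\to\infty$ is at most $C\|g\|_\infty\nu$.

Let $\psi=\eta(u)\zeta$, with $\eta$ bounded and Lipschitz and $\zeta\in C^\infty(\R^N)$. The function $g(w)\psi h_l(u)$ lies in $X$ and vanishes unless $v<u<2l$. It is therefore admissible in \eqref{K1} for both $u$ and $v$, and
\begin{equation}\label{id}
\Big|\int h_l(u)\,J\cdot\nabla(g(w)\psi)-\int\psi\,dF_l^g\Big|\le2\int|g(w)\psi|\,d\gamma .
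\end{equation}
With $g(t)=T_k(t^+)$ and $\psi=\zeta\ge0$, we get
\begin{equation}\label{Dk}
\int_{\{0<w<k\}}D\,\zeta\le k\int|J||\nabla\zeta|+Ck\int\zeta\,d(\nu+\gamma).
\end{equation}
In particular $D$ is integrable on $\{0<w<k\}$. If $\supp g\subset[0,k]$, then \eqref{i1}, \eqref{en} and \eqref{Dk} give
\begin{equation}\label{cpt}
|F_l^g|(\R^N)\le Cl^{-1}k^{1/2}l^{1/2}\to0\quad\text{as }l\to\infty .
\end{equation}

A \emph{step function} will mean a non-decreasing Lipschitz function $\phi$ that equals $0$ on $(-\infty,0]$ and $1$ near $+\infty$. A \emph{defect measure} of $(u,v)$ is a weak$^*$ limit $F$ of $F^\phi_l$ along a sequence $l\to\infty$. By \eqref{cpt}, it does not depend on the step function $\phi$. Moreover $|F|\le C\nu$. Suppose that $\chi=\phi(w)\eta(u)$, where $0\le\eta\le1$ is Lipschitz and equals $1$ near $+\infty$. Then \eqref{id} gives
\begin{equation}\label{Fid}
\int\zeta\,dF\le\int\chi\,J\cdot\nabla\zeta+\int\zeta\,|J\cdot\nabla\chi|+2\int\zeta\,d\gamma\qquad\text{for }0\le\zeta\in C_c^\infty(\R^N).
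\end{equation}

\begin{prop}\label{key}
Let \eqref{H1} and \eqref{H2} hold. Let $u,v\in\K(\nu,\gamma)$, where $\nu$ is concentrated on a set of zero capacity. Then every defect measure of $(u,v)$ satisfies $F\le0$.
\end{prop}

\section{Proof of Theorems~\ref{kato} and~\ref{exist} completed}\label{s3}

\subsection{Proof of Theorem~\ref{kato}}
We absorb $\Phi(x,u)$ and $\Phi(x,v)$ into $\mu_0$ and $\mu_0'$, so it is enough to prove \eqref{K} for $\Phi=0$. Let $\phi(t)=T_k(t^+)/k$, $J=A_u-A_v$ and $l>k$. The function
$$\varphi_l=\phi(u-v)\,h_l(u)\,h_l(-v)$$
vanishes unless $-2l<v<u<2l$. Using it in both equations, we obtain
\begin{equation}\label{sub}
\int_\Omega\phi'(u-v)D_{u,v}\,h_l(u)h_l(-v)=\int_\Omega\varphi_l\,d(\mu_0-\mu_0')+I_l(u,v)+I_l(-v,-u),
\end{equation}
where
$$I_l(u,v):=\frac1l\int_{\{l<u<2l\}}\phi(u-v)\,h_l(-v)\,J\cdot\nabla u .$$

By Lemma~\ref{pm}, $u^+$ and $v^+$ belong to a common class $\K(\mu_s^+,\gamma)$. Let $F_l^\phi$ be associated with $(u^+,v^+)$. On $\{v>0\}$, the integrand of $I_l(u,v)$ is the density of $F_l^\phi$. On $\{v\le0\}\cap\{l<u<2l\}$ we have $\phi(u-v)=1$, and this density is $E_u/l$. Hence
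$$I_l(u,v)\le F_l^\phi(\R^N)+R_l,\qquad R_l:=\frac1l\int_{\{l<u<2l,\ -2l<v<0\}}|A_v\cdot\nabla u| .$$
Let $\zeta:\R^N\to[0,1]$ be continuous. Young's inequality and \eqref{two}, applied to $u^+$ and $v^-$, give
$$\limsup_{l\to\infty}R_l\le2\eps|\mu_s|(\Omega)+C_\eps\Big(\int\zeta\,d\mu_s^-+\int(1-\zeta)\,d\mu_s^+\Big).$$
Since $\mu_s^+\perp\mu_s^-$, we conclude that $R_l\to0$. The measures $F_l^\phi$ are supported in $\overline\Omega$, so Proposition~\ref{key} yields $\limsup_lI_l(u,v)\le0$. The same holds for $I_l(-v,-u)$. As $u$ and $v$ are finite q.e., letting $l\to\infty$ in \eqref{sub} proves \eqref{K}.

Now let $\mu_0\le\mu_0'$. Then \eqref{K} gives $\nabla u=\nabla v$ a.e.\ on $\{u>v\}$. Only the cut-offs contribute to $\nabla\varphi_l$, and $\|\nabla\varphi_l\|_{L^1}\le Cl^{-1}\sum_jl^{1/p_j}\to0$ by \eqref{en}. By Poincar\'e's inequality $\phi(u-v)=0$ a.e., that is, $u\le v$. \qed

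\subsection{Proof of Theorem~\ref{exist}}
Each $u_n$ is a renormalized solution whose datum has no concentrated part. By Lemmata~\ref{pm} and~\ref{glob}, we can apply Lemma~\ref{comp}(a) to $u_n^\pm$, and the medians there are bounded. Along a subsequence, $u_n\to u$ and $\nabla u_n\to\nabla u$ a.e., $T_k(u_n)\rightharpoonup T_k(u)$ in $\Wo(\Omega)$, and $A_{u_n}\to A_u$ in $L^1(\Omega)$. Hence (i) holds, $u$ is finite q.e., and $\mathcal Au=\mu$ in $\mathcal D'(\Omega)$.

If $z_n\rightharpoonup z$ in $\Wo(\Omega)$ and $\{z_n\}$ is bounded in $L^\infty$, then $\int z_n\,d\mu_{0,n}\to\int z\,d\mu_0$. To see this, replace both measures by $\mu_{0,i}$ with $i$ large and fixed. Testing with $(1-h_l(\pm u_n))\zeta$, where $0\le\zeta\in C^\infty(\R^N)$, we thus obtain
\begin{equation}\label{top}
\limsup_{l\to\infty}\,\limsup_{n\to\infty}\frac1l\int_{\{l<\pm u_n<2l\}}E_{u_n}\zeta\le\int\zeta\,d\mu_s^\pm .
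\end{equation}

Let $\varphi$ be as in (ii). Choose a compact set $K$ with $\cp K=0$ and $|\mu_s|(\Omega\setminus K)<\eps$. Let $\psi\in C_c^\infty(\R^N)$ satisfy $0\le\psi\le1$ and $\psi=1$ on $K$. We test the $n$-th equation with $h_l(|u_n|)\varphi(1-\psi)$ and let first $n$, then $l$, tend to infinity. By \eqref{top},
$$\Big|\int_\Omega A_u\cdot\nabla(\varphi(1-\psi))-\int_\Omega\varphi(1-\psi)\,d\mu_0\Big|\le2\eps\|\varphi\|_\infty .$$
We can let $\psi\to0$ in energy and q.e. Letting then $\eps\to0$ proves (ii).

Finally, let $\nu^\pm$ be weak$^*$ limits on $\overline\Omega$ of the measures in (iii), along a common sequence. By \eqref{top} and Fatou's lemma, $\nu^\pm\le\mu_s^\pm$. Using (ii) with $h_l(|u|)\zeta$, $\zeta\in C_c^\infty(\Omega)$, and comparing with $\mathcal Au=\mu$, we get $\nu^+-\nu^-=\mu_s$. Thus $\nu^\pm=\mu_s^\pm$, and (iii) follows. \qed

\section{Positivity and a Liouville theorem}\label{s4}

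Although the strong maximum principle fails, positivity does spread when the equation holds in a large enough box. Only \eqref{H1} is used in this section.

\begin{lemma}\label{pos}
For every $\delta\in(0,1)$ there are $R>1$ and $c\in(0,1)$ with the following property. If $z\ge0$ is a weak supersolution in a neighbourhood of $\overline{Q_R}$ and $|\{z\ge\delta\}\cap Q_1|\ge\delta$, then $z\ge c$ a.e.\ in $Q_1$.
\end{lemma}

\begin{proof}
Put $Z=\{z\ge\delta\}\cap Q_1$. Minimizing a convex functional, we find $\Gamma\in\Wo(Q_R)$ with $0\le\Gamma\le\delta$ and
$$\mathcal A\Gamma=\one_Z(\delta-\Gamma)\quad\text{in }Q_R .$$
The function $(\Gamma-z)^+$ vanishes on $Z$. Testing with it gives $\Gamma\le z$, so it suffices to bound $\Gamma$ from below.

Let $a=\int_Z(\delta-\Gamma)\le2^N$. Then $\int_{\{\Gamma<k\}}E_\Gamma\le ak$ for all $k$. By \eqref{sob} we have $\int_Z\Gamma\le Ca^{s/N}$, so $a\ge\delta^2-Ca^{s/N}$. Thus $a\ge c_0(\delta)>0$, whatever $R$ is.

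Consider the box $Q=Q(\kappa,\kappa^{p_*})$, for which $m=1$. Its half-sides $r_j=\kappa^{1-p_*/p_j}$ all tend to infinity as $\kappa\to0$, because $p_N<p_*$. We take $\kappa$ small and $R=\max_jr_j$. Let $\widetilde\Gamma$ be $\Gamma$ rescaled in $Q$. Its source has mass $a$ and is supported in $Q_{1/2}$. Testing with a cut-off function gives $\int_{Q_1}|A_{\widetilde\Gamma}|\ge c_0/C$. Since $\int_{\{\widetilde\Gamma<k\}}E_{\widetilde\Gamma}\le2^Nk$, H\"older's inequality and Lemma~\ref{glob} give, for $\theta>0$,
$$\frac{c_0}C\le C\sum_j\theta^{1/p_j'}+C\sum_j|\{\widetilde\Gamma\ge\theta\}\cap Q_1|^{b_j}.$$
So there are $\theta,c_1>0$, independent of $\kappa$, such that $\Gamma\ge\theta\kappa$ on a fraction $c_1$ of $Q$. Fix $\kappa$ so small that $\sum_j3/r_j<c_1$. Then there is a set of positive measure of points $y$ such that
\begin{equation}\label{far}
\Gamma(y)\ge\theta\kappa\quad\text{and}\quad|y_j|>3\ \text{ for all }j .
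\end{equation}

For $1\le b<R$, the function $\Gamma$ is a weak solution in the cap $Q_R\cap\{x_j>b\}$. Its reflection in $\{x_j=b\}$ is a non-negative supersolution there, with the same values on that hyperplane. By comparison, $\Gamma$ lies below its reflection in the cap. The same is true in $Q_R\cap\{x_j<-b\}$. Therefore $\Gamma(x)\ge\Gamma(y)$ for almost all pairs $x,y\in Q_R$ that differ only in the $j$-th coordinate, with $|x_j|<1$ and $|y_j|>3$. Changing the coordinates of the points in \eqref{far} one at a time, we obtain $\Gamma\ge\theta\kappa$ a.e.\ in $Q_1$.
\end{proof}

\begin{lemma}\label{liou}
There is $\eps_0\in(0,1)$ with the following property. Let $U$ be a weak solution in $\R^N$. Suppose that, for a sequence $\varrho\to0$, there are numbers $k\in[1,\varrho^{-\eps_0}]$ with $G_U(Q(k,\varrho))\le m(k,\varrho)$. Then $U$ is constant.
\end{lemma}

\begin{proof}
Take $R$ and $c$ from Lemma~\ref{pos} with $\delta=1/2$, and put $\theta=1-c$. Choose $L>R^{p_N}$ so large that $\theta=L^{-2\eps_0}$ with $\eps_0<1$. We claim that
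\begin{equation}\label{dec}
\osc_{Q(\kappa,\lambda)}U\le\kappa\quad\Longrightarrow\quad\osc_{Q(\theta\kappa,L\lambda)}U\le\theta\kappa .
\end{equation}
Indeed, rescale in $Q(\kappa,L\lambda)$ and add a constant. We obtain a solution $z$ with values in $[0,1]$ near $\overline{Q_R}$. Lemma~\ref{pos} applies to $z$ or to $1-z$. Hence $\osc_{Q_1}z\le\theta$, which implies \eqref{dec}.

Lemma~\ref{sup}, applied to $\pm U$ rescaled in $Q(k,\varrho)$, gives $\osc U\le C_0k$ on $Q(k/2,\varrho)$, with $C_0\ge1$. This box contains $Q(C_0k,C_1\varrho)$ for $C_1=(2C_0)^{p_N}$. By \eqref{dec},
$$\osc_{Q(\kappa_i,\lambda_i)}U\le\kappa_i,\qquad\text{where }\kappa_i=C_0k\theta^i\text{ and }\lambda_i=C_1\varrho L^i .$$
Given $\delta\in(0,1)$, let $i$ be the first index with $\kappa_i\le\delta$. Then $\kappa_i>\theta\delta$, and so $L^i\le C_\delta k^{1/(2\eps_0)}\le C_\delta\varrho^{-1/2}$. Thus $\lambda_i\to0$ as $\varrho\to0$, and the boxes $Q(\kappa_i,\lambda_i)$ exhaust $\R^N$. Hence $\osc_{\R^N}U\le\delta$.
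\end{proof}

\section{Proof of Proposition~\ref{key}}\label{s5}

We keep the notation $w,J,D,\mathcal E$ of Section~\ref{s2}.

\subsection{A logarithmic estimate}
\begin{lemma}\label{log}
Let $\eta_\tau=1-h_\tau(u)$. For large $\tau$ there are step functions $\phi_\tau$, equal to $1$ on $[\tau,\infty)$, such that
$$\lim_{\tau\to\infty}\int\eta_\tau^2\big(\phi_\tau'(w)+\tau\phi_\tau'(w)^2\big)D=0 .$$
\end{lemma}

\begin{proof}
By \eqref{Dk}, and since $u$ is finite q.e.,
$$e_\tau:=\int_{\{0<w<1,\ u>\tau\}}D+2\gamma(\{u>\tau\})\to0\quad\text{as }\tau\to\infty .$$
Put $\eps=\max\{e_\tau,\tau^{-1/2}\}$ and $b=\eps\tau\ge1$. We use \eqref{id} with $\psi=\eta_\tau^2$ and the function $g$ given for $t>0$ by
$$g(t)=T_1(t)\Big(\frac1{t+b}-\frac1{\tau+b}\Big)^+ .$$
It has compact support, so the term $F_l^g$ disappears as $l\to\infty$, by \eqref{cpt}. We have $0\le g\le1/b$, and $g'(t)\le b^{-1}\one_{\{t<1\}}-T_1(t)(t+b)^{-2}$ on $(0,\tau)$. Hence
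$$I:=\int_{\{0<w<\tau\}}\frac{T_1(w)\,\eta_\tau^2D}{(w+b)^2}\le\frac{e_\tau}b+2\int_{\{0<w<\tau\}}\frac{T_1(w)\,\eta_\tau\,|J\cdot\nabla\eta_\tau|}{w+b}.$$
By \eqref{i1} and \eqref{en}, the last integral is at most
$$CI^{1/2}\Big(\tau^{-2}\int_{\{v<u<2\tau\}}\mathcal E\Big)^{1/2}\le C(I/\tau)^{1/2}.$$
As $e_\tau/b\le1/\tau$, we obtain $I\le C/\tau$, and so
$$\tau\int_{\{b<w<\tau\}}\eta_\tau^2\,w^{-2}D\le C .$$
Let $\phi_\tau(t)=\log(t/b)/\log(1/\eps)$ on $[b,\tau]$, extended by $0$ and $1$. The integral in the statement is then at most $C/\log(1/\eps)$, which tends to $0$.
\end{proof}

\subsection{Choice of the boxes}
Suppose, by contradiction, that $F^+\ne0$. Since $|F|\le C\nu$, there are $f_0>0$ and a compact set $K$ such that
\begin{equation}\label{Kset}
\cp K=0,\qquad\nu(K)>0,\qquad F\ge f_0\nu-C\nu|_{K^c}.
\end{equation}
In particular $|K|=\gamma(K)=0$. For each $n\ge2$ we make the following choices, in this order.

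By Lemma~\ref{log}, we take $\tau_n\ge n$ so large that, with $t_n=n\tau_n$, $\phi_n=\phi_{\tau_n}$ and $\eta_n=\eta_{\tau_n}$, the function
$$\omega_n:=\eta_n^2\big(\phi_n'(w)+t_n\phi_n'(w)^2\big)D$$
has integral at most $1/n$. We also require $t_n^{1-p_*/p_N}\le n^{-3}$.

Next, let $\widehat\phi_n(t)=T_1(t^+/(nt_n))$. Since $\widehat\phi_n'(w)D\in L^1$ and $|K|=0$, there is an open set $O_n\supset K$ with $\int_{O_n}\widehat\phi_n'(w)D\le1/n$. We choose $\Lambda_n\ge t_n^{p_*}$ so large that $K+nQ(t_n,\Lambda_n)\subset O_n$.

Let $K_n$ be the $1/n$-neighbourhood of $K$. The measures
$$\rho_n:=(\gamma+\nu|_{K^c})|_{K_n}+\big(\omega_n+\one_{O_n}\widehat\phi_n'(w)D\big)dx$$
have total mass tending to $0$.

For $\lambda\in2^{\mathbb Z}$, and with $\eps_0$ from Lemma~\ref{liou}, we define
$$\kappa(\lambda)=t_n\min\{1,(\lambda/\Lambda_n)^{-\eps_0}\},\qquad B_\lambda=Q(\kappa(\lambda),\lambda),\qquad m_\lambda=m(\kappa(\lambda),\lambda).$$
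We omit the index $n$ from these symbols. The boxes $B_\lambda$ decrease with $\lambda$. For dyadic $\varrho<1$ we have
\begin{equation}\label{doub}
1\le\frac{\kappa(\varrho\lambda)}{\kappa(\lambda)}\le\varrho^{-\eps_0},\qquad\varrho^{-1/p_N}B_\lambda\subset B_{\varrho\lambda}\subset\varrho^{-2}B_\lambda,\qquad m_{\varrho\lambda}\le C_\varrho m_\lambda .
\end{equation}
We shall use the following covering property. Fix $L\ge1$, and attach to each point $x$ of a bounded set a box $x+LB_\lambda$, with $\lambda$ bounded from below. Then there is a disjoint subfamily whose doubles cover the set. It is obtained by choosing the largest boxes first.

Set
$$\mathfrak M(x,\lambda):=\nu(x+B_\lambda)+G_u(x+B_\lambda)+G_v(x+B_\lambda).$$
We say that $x\in K$ \emph{stops} if $\mathfrak M(x,\lambda)>m_\lambda$ for some $\lambda$. By \eqref{en} and Lemma~\ref{glob}, applied after rescaling, this inequality forces $m_\lambda\le M_0$, where $M_0$ does not depend on $n$ or $x$. Hence it forces $\lambda\ge t_n^{p_*}/C$. Let $\lambda(x)$ be the smallest such $\lambda$. The diameter of $B_{\lambda(x)}$ is at most $Ct_n^{1-p_*/p_N}\le Cn^{-3}$. By minimality and \eqref{doub},
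\begin{equation}\label{mass}
\nu(x+LB_{\lambda(x)})\le C_L\,m_{\lambda(x)}\qquad\text{for every }L\ge1 .
\end{equation}

\begin{lemma}\label{stop}
For each $n$, $\nu$-almost every point of $K$ stops.
\end{lemma}

\begin{proof}
Let $Z\subset K$ be the set of points that do not stop. Take $\psi\in C_c^\infty(\R^N)$ with $\psi\ge1$ on $K$ and $\int E_\psi$ small. For $x\in Z$, let $\psi_\lambda$ be the mean of $\psi$ on $x+B_\lambda$. Then $\psi_1\le1/2$ by \eqref{sob}, while $\psi_\lambda\to\psi(x)\ge1$ as $\lambda\to\infty$. If $\int_{x+B_\lambda}E_\psi\le\delta m_\lambda$, then \eqref{doub} and the $L^1$ Poincar\'e inequality in a box give
$$|\psi_{2\lambda}-\psi_\lambda|\le C\sum_j\delta^{1/p_j}\kappa(\lambda)^{1/p_j'} .$$
The sum of the right-hand side over all dyadic $\lambda\ge1$ is less than $1/2$ if $\delta=\delta(n)$ is small. So for each $x\in Z$ there is $\lambda\ge1$ with
$$\int_{x+B_\lambda}E_\psi>\delta m_\lambda\ge\delta\,\nu(x+2B_\lambda)/C ,$$
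where the last inequality holds because $x$ does not stop. The covering property yields $\nu(Z)\le C\delta^{-1}\int E_\psi$. This is arbitrarily small, since $\cp K=0$.
\end{proof}

Fix $L\ge1$. For all large $n$ there is a stopping point $x$ such that
$$\rho_n(x+LB_{\lambda(x)})\le m_{\lambda(x)}/L .$$
Otherwise Lemma~\ref{stop}, the covering property and \eqref{mass} would give $\nu(K)\le C_L\,\rho_n(\R^N)$ for infinitely many $n$, which is absurd. By a diagonal argument we find $L_n\to\infty$, with $L_n\le n$, and stopping points $x_n$ such that
\begin{equation}\label{good}
\rho_n(x_n+L_nB_{\lambda_n})=o(m_{\lambda_n}),\qquad\lambda_n:=\lambda(x_n).
\end{equation}
For large $n$ these enlarged boxes lie in $K_n$. Passing to a subsequence, we are in one of two situations for all $n$.

\smallskip
{\em Type I:} $\lambda_n\le\Lambda_n$. Then $\kappa(\lambda_n)=t_n$.

{\em Type II:} $\lambda_n>\Lambda_n$. Then $\kappa(\lambda_n)\le t_n$ and $x_n+L_nB_{\lambda_n}\subset O_n$.

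\subsection{The blow-up and the proof in Case 1}
We rescale $u,v,\nu,\gamma,F$ in the box $x_n+B_{\lambda_n}$, and call the results $U_n,V_n,\nu_n,\gamma_n,F_n$. Put $W_n=U_n-V_n$ and $J_n=A_{U_n}-A_{V_n}$. By the definition of $\lambda_n$,
\begin{equation}\label{nondeg}
\nu_n(Q_1)+G_{U_n}(Q_1)+G_{V_n}(Q_1)>1 .
\end{equation}
Moreover, for each dyadic $\varrho<1$ there is $k_n\in[1,\varrho^{-\eps_0}]$ with
\begin{equation}\label{grow}
(\nu_n+G_{U_n}+G_{V_n})(Q(k_n,\varrho))\le m(k_n,\varrho).
\end{equation}
Thus $\nu_n$, $A_{U_n}$ and $A_{V_n}$ have locally bounded mass, while $\gamma_n\to0$ locally by \eqref{good}.

We apply Lemma~\ref{comp}. Along a subsequence, $\nu_n\rightharpoonup\nu_\infty$, and $U_n-c_n\to U$, $V_n-c_n'\to V$ a.e., for some constants $c_n,c_n'\ge0$. The fluxes converge in $L^1_{\rm loc}$, and
$$\mathcal AU=\mathcal AV=\nu_\infty,\qquad J_n\to J_\infty:=A_U-A_V,\qquad\dv J_\infty=0 .$$

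\medskip
{\sc Step 1.} {\em We have $\nu_\infty\neq0$.}

Otherwise $U$ and $V$ are weak solutions in $\R^N$. By \eqref{grow} and Lemma~\ref{liou}, they are constant. Then the left-hand side of \eqref{nondeg} tends to $0$, a contradiction.

\medskip
{\sc Step 2.} {\em For every cube $Q$ there is $\theta>0$ such that $\lim U_n\ge2\theta$ and $\lim V_n\ge2\theta$ a.e.\ in $Q$.}

We may assume that $c_n\to c\in[0,\infty]$. If $c=\infty$, then $U_n\to\infty$ a.e. If $c<\infty$, then $\min\{U+c,1\}$ is a non-negative weak supersolution in $\R^N$. It is not identically zero, by Step~1. We rescale it in a box $Q(1,\lambda)$ that contains $Q$ and meets $\{U+c>0\}$ in positive measure. Lemma~\ref{pos} then gives the claim for $U_n$. The same argument applies to $V_n$.

Inequality \eqref{C-} with $a=0$ and the convergence of the fluxes now show the following. For every cube $Q$ there is $\theta>0$ such that
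\begin{equation}\label{low}
\sup_{0<b\le\theta}\frac1b\Big(\int_{Q\cap\{U_n<b\}}E_{U_n}+\int_{Q\cap\{V_n<b\}}E_{V_n}\Big)\to0\quad\text{as }n\to\infty .
\end{equation}

\medskip
{\sc Step 3.} {\em The limit inequality.}

Let $\chi_n$ be the function $\phi_n(w)\eta_n^2$ for Type~I, and $\widehat\phi_n(w)$ for Type~II, written in the rescaled variables. We may assume that $\chi_n\rightharpoonup\chi$ weakly$^*$ in $L^\infty$.

We claim that $J_n\cdot\nabla\chi_n\to0$ in $L^1_{\rm loc}$. Note that $J_n\cdot\nabla\chi_n\,dy$ is the rescaling of the corresponding measure in the original variables. For Type~II, the claim therefore follows from \eqref{good}. For Type~I, the term containing $\phi_n'$ is again controlled by \eqref{good}. Since $\tau_n/t_n=1/n$, the term containing $\nabla\eta_n$ is bounded by
$$Cn\,\one_{\{V_n<U_n<2/n\}}(E_{U_n}+E_{V_n}),$$
which tends to $0$ in $L^1_{\rm loc}$ by \eqref{low}. This proves the claim.

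By \eqref{Kset} and \eqref{good}, $\liminf\int\zeta\,dF_n\ge f_0\int\zeta\,d\nu_\infty$ for $0\le\zeta\in C_c^\infty(\R^N)$. Passing to the limit in the rescaled form of \eqref{Fid}, we get
\begin{equation}\label{lim}
\int\chi\,J_\infty\cdot\nabla\zeta\ge f_0\int\zeta\,d\nu_\infty\qquad\text{for }0\le\zeta\in C_c^\infty(\R^N).
\end{equation}
Since $\dv J_\infty=0$ and $\nu_\infty\ne0$, \emph{the function $\chi$ is not constant}.

\medskip
{\sc Step 4.} {\em Type II does not occur.}

For Type~II we have $\chi_n=T_1(\delta_nW_n^+)$, with $\delta_n=\kappa(\lambda_n)/(nt_n)\to0$. Since $W_n-(c_n-c_n')$ has a finite limit a.e., a subsequence of $\{\chi_n\}$ converges a.e.\ to a constant. This contradicts Step~3.

\medskip
{\sc Step 5.} {\em For Type I, we have $\partial_j\chi=0$ whenever $p_j\le2$.}

Fix a cube $Q$, and take $\theta$ as in Step~2 and \eqref{low}. Let $\Phi_n=\phi_n(t_nW_n)$, so that $\chi_n=\Phi_n$ on $\{U_n\ge2/n\}$. The second term of $\omega_n$ and \eqref{good} give
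\begin{equation}\label{zero}
\int_{Q\cap\{U_n\ge2/n\}}t_n^2\,\phi_n'(t_nW_n)^2\,D_{U_n,V_n}\to0 .
\end{equation}
For $k\ge1$ consider the cut-off
$$\xi_n=\big(1-h_{\theta/2}(U_n)\big)\,h_k(|U_n-c_n|)\,h_k(|V_n-c_n'|).$$
For large $n$, it vanishes outside $\{U_n\ge2/n\}$. By \eqref{C-}, the integral of $E_{U_n}+E_{V_n}$ over $Q\cap\{\xi_n\neq0\}$ is at most $Ck$. As $0\le2-p_j\le p_j$, it follows from \eqref{i2}, \eqref{zero} and the Cauchy--Schwarz inequality that
$$\int_Q\xi_n|\partial_j\Phi_n|\to0 .$$
By \eqref{low} and \eqref{C-}, $\limsup_n\int_Q|\partial_j\xi_n|\le Ck^{-1/p_j'}$. Finally, $\xi_n\to\xi^k:=h_k(|U|)h_k(|V|)$ a.e.\ in $Q$, so $\xi_n\Phi_n=\xi_n\chi_n\rightharpoonup\xi^k\chi$. Hence $\partial_j(\xi^k\chi)$ is a measure of mass at most $Ck^{-1/p_j'}$ in $Q$. Letting $k\to\infty$ proves Step~5.

\medskip
In Case~1, Step~5 shows that $\chi$ is constant, contrary to Step~3. This proves Proposition~\ref{key} in Case~1.

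\subsection{The proof in Case 2}
By \eqref{H2} and Steps~3--5, we are in Type~I, and $\chi=\chi(x_N)$ is not constant. We now write $x=(x',x_N)$ for the blow-up variable and $J$ for $J_\infty$.

If $|c_n-c_n'|\to\infty$ along a subsequence, then $\chi$ is constant. So, after passing to a subsequence and adding a constant to $V$, we have $W_n\to W:=U-V$ a.e. Then, almost everywhere,
\begin{equation}\label{phase}
\chi=1\ \text{ on }\{W>0\},\qquad\chi=0\ \text{ on }\{W<0\},\qquad J=0\ \text{ on }\{W=0\}.
\end{equation}
Recall from Lemma~\ref{comp} that $U$ and $V$ are locally bounded from below. From \eqref{Dk}, \eqref{C-} and Fatou's lemma we get, for $0\le\zeta\in C_c^\infty(\R^N)$ and $k\ge1$,
\begin{equation}\label{lin}
\int_{\{0<W<k\}}D_{U,V}\,\zeta+\int_{\{U<k\}}E_U\,\zeta+\int_{\{V<k\}}E_V\,\zeta\le C_\zeta\,k .
\end{equation}

\medskip
{\sc Step 6.} {\em The function $\chi$ jumps across a hyperplane.}

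By \eqref{lim}, $\Xi:=-\dv(\chi J)$ is a Radon measure with $\Xi\ge f_0\nu_\infty$. Choose $0\le\zeta_0\in C_c^\infty(\R^{N-1})$ such that $\zeta_0(x')\,\Xi\ne0$. Let $\overline\Xi$ be the projection of this measure onto the $x_N$-axis, and set
$$\mathcal J(r):=\int_{\R^{N-1}}J_N(x',r)\,\zeta_0(x')\,dx' .$$
Since $\dv J=0$, the function $\mathcal J$ is locally absolutely continuous, with $\mathcal J'=\sum_{j<N}\int J_j\,\partial_j\zeta_0\,dx'$. As $\chi$ depends only on $x_N$,
\begin{equation}\label{1d}
\chi\mathcal J'-(\chi\mathcal J)'=\overline\Xi\ge0,\qquad\overline\Xi\ne0 .
\end{equation}
Hence $\chi\mathcal J\in BV_{\rm loc}(\R)$, and $\chi\in BV_{\rm loc}(O)$ on the open set $O=\{\mathcal J\neq0\}$. By \eqref{phase}, $\mathcal J=0$ a.e.\ on $\{0<\chi<1\}$. So $\chi$ takes only the values $0$ and $1$ in $O$, and its jumps there are isolated.

Suppose that $\chi$ has no jump in $O$. Then $\chi\mathcal J$ equals $\mathcal J$ on some components of $O$ and vanishes elsewhere. It is therefore locally absolutely continuous with derivative $\chi\mathcal J'$, contrary to \eqref{1d}.

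Thus $\chi$ jumps at some point of $O$. After a translation and possibly a reflection in $x_N$, we may assume that $\mathcal J(0)\ne0$, and that $\chi=0$ on $(-d,0)$ and $\chi=1$ on $(0,d)$, for some $d>0$. In the slabs $\{0<\pm x_N<d\}$ we have $\Xi=0$, hence $\nu_\infty=0$. So $U$ and $V$ are weak solutions in both slabs. By \eqref{phase},
\begin{equation}\label{ord}
U\ge V\ \text{ in }\{0<x_N<d\},\qquad U\le V\ \text{ in }\{-d<x_N<0\}.
\end{equation}
Fix $\zeta=\zeta_0(x')\zeta_1(x_N)$, where $0\le\zeta_1\in C_c^\infty(-d/2,d/2)$ is even and $\zeta_1(0)=1$. By \eqref{1d},
\begin{equation}\label{jump}
\int_{\{x_N>0\}}J\cdot\nabla\zeta=|\mathcal J(0)|>0 .
\end{equation}
We shall contradict \eqref{jump}. For a function $P$, we write $P^*(x)=P(x',-x_N)$.

\medskip
{\sc Step 7.} {\em For $P=U$ and for $P=V^*$, we have}
\begin{equation}\label{sym}
\lim_{k\to\infty}\frac1k\int_{\{x_N>0,\ k<P-P^*<2k\}}D_{P,P^*}\,\zeta=0 .
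\end{equation}

In both cases $P$ is a weak solution in $\{0<x_N<d\}$, and $\min\{P,M\}$ is a weak supersolution in $\R^N$ for every $M$. Let $0<c<d/4$ and $P^c(x)=P(x',2c-x_N)$. Choose $M$ larger than the supremum of $P$ near $\supp\zeta\cap\{x_N\ge c\}$. The non-negative function
$$\varphi=\zeta\,\big(1-h_k(P-P^c)\big)\one_{\{x_N>c\}}$$
does not change if $P^c$ is replaced by $\min\{P^c,M\}$. It belongs to $X$, because $P=P^c$ on $\{x_N=c\}$. We use it for the solution $P$ and for the supersolution $\min\{P^c,M\}$, and subtract:
$$\frac1k\int_{\{x_N>c,\ k<P-P^c<2k\}}D_{P,P^c}\,\zeta\le\int_{\{P-P^c>k\}}\big(|A_P|+|A_{P^c}|\big)|\nabla\zeta| .$$
As $c\to0$, the functions $P^c$ and $\nabla P^c$ tend to $P^*$ and $\nabla P^*$ locally in measure, and $A_{P^c}\to A_{P^*}$ in $L^1_{\rm loc}$. By Fatou's lemma, the expression in \eqref{sym} is at most
$$\int_{\{P-P^*\ge k\}}(|A_P|+|A_{P^*}|)|\nabla\zeta| ,$$
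which tends to $0$ as $k\to\infty$.

\medskip
{\sc Step 8.} {\em Conclusion.}

Let $H_k=h_k(U-U^*)\,h_k(V^*-V)$. In the upper slab we have $U^*\le V^*$, by \eqref{ord}. Therefore
\begin{equation}\label{4k}
W\le(U-U^*)+(V^*-V)<4k\qquad\text{on }\{0<x_N<d\}\cap\{H_k>0\}.
\end{equation}
For $\delta>0$ and $l\ge1$, consider
$$\varphi=\zeta\,H_k\,h_l(U)\,T_\delta(W^+)/\delta .$$
It does not change if $U,V,U^*,V^*$ are truncated at a sufficiently high level, so $\varphi\in X$. By \eqref{ord} it vanishes for $x_N<0$. On $\{\varphi\neq0\}$ we have $V<U<2l$, so $J_j\in L^{p_j'}$ there for all $j$.

For $c>0$, the function $(1-h_c(x_N))\varphi$ is admissible for both $U$ and $V$ in the upper slab. The error caused by this cut-off is at most
$$\frac1c\int_{\{0<x_N<2c\}}|J_N|\,\varphi\le C\,\|J_N\one_{\{\varphi\ne0\}}\|_{L^{p_N'}}\|\partial_N\varphi\|_{L^{p_N}(\{0<x_N<2c\})},$$
and it tends to $0$ as $c\to0$. Hence $\int J\cdot\nabla\varphi=0$.

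We expand this identity. The term containing $\nabla T_\delta(W^+)$ is non-negative. By \eqref{i1}, \eqref{lin} and \eqref{4k}, the term containing $\nabla h_l(U)$ is at most $C(k/l)^{1/2}$ in absolute value. Letting $l\to\infty$ and then $\delta\to0$, and using \eqref{phase}, we obtain
$$\int_{\{x_N>0\}}H_k\,J\cdot\nabla\zeta\le\int_{\{x_N>0,\ 0<W<4k\}}\zeta\,|J\cdot\nabla H_k| .$$
We apply \eqref{i3} to the triples $(\nabla U,\nabla V,\nabla U^*)$ and $(\nabla V,\nabla U,\nabla V^*)$. The right-hand side is then at most
$$\frac{2\eps}k\int_{\{0<W<4k\}}D_{U,V}\,\zeta+\frac{C_\eps}k\sum_{P\in\{U,V^*\}}\int_{\{x_N>0,\ k<P-P^*<2k\}}D_{P,P^*}\,\zeta .$$
By \eqref{lin} and \eqref{sym}, its upper limit as $k\to\infty$ is at most $C\eps$. Since $H_k\to1$ a.e.\ and $\eps$ is arbitrary, we conclude that $\int_{\{x_N>0\}}J\cdot\nabla\zeta\le0$. This contradicts \eqref{jump} and ends the proof of Proposition~\ref{key}. \qed

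\appendix
\section{}

\begin{lemma}
For $\xi,\xi',\xi''\in\R^N$ and $\eps>0$, we have
\begin{gather}
|(A(\xi)-A(\xi'))\cdot\xi|\le C\,D(\xi,\xi')^{1/2}\big(E(\xi)+E(\xi')\big)^{1/2},\label{i1}\\
|\xi_j-\xi_j'|\le C\,D(\xi,\xi')^{1/2}\big(|\xi_j|+|\xi_j'|\big)^{1-p_j/2}\quad\text{if }p_j\le2,\label{i2}\\
|(A(\xi)-A(\xi'))\cdot(\xi-\xi'')|\le\eps D(\xi,\xi')+C_\eps D(\xi,\xi'').\label{i3}
\end{gather}
\end{lemma}

\begin{proof}
The quantity $|A_j(\xi)-A_j(\xi')|$ is comparable to $(|\xi_j|+|\xi_j'|)^{p_j-2}|\xi_j-\xi_j'|$. This gives \eqref{i1} and \eqref{i2}. It is also comparable to the value at $t=|\xi_j-\xi_j'|$ of the increasing, doubling function $t\mapsto(|\xi_j|+t)^{p_j-2}t$. Inequality \eqref{i3}, a shifted Young inequality as in \cite{DE}, follows by distinguishing for each $j$ whether or not $|\xi_j-\xi_j''|\le\eps|\xi_j-\xi_j'|$.
\end{proof}

We recall Troisi's inequality \cite{T}. With $p^*=Np/(N-p)=N/(s-1)$, it states that
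\begin{equation}\label{sob}
\|z\|_{L^{p^*}}^N\le C\prod_j\|\partial_jz\|_{L^{p_j}}\le C\Big(\int E_z\Big)^s\qquad\text{for }z\in X .
\end{equation}
The next estimate is of the type introduced in \cite{BG,B6,BGM}.

\begin{lemma}\label{glob}
Suppose that $T_k(z)\in X$ and $\int_{\{|z|<k\}}E_z\le Mk$ for all $k>0$. Then
$$|\{|z|>k\}|\le CM^{s/(s-1)}k^{-q},\qquad\int_Z|A_z|\le C\sum_jM^{a_j}|Z|^{b_j}$$
for every measurable set $Z$. The positive numbers $C,a_j,b_j$ depend only on the exponents.
\end{lemma}

\begin{proof}
The first bound is \eqref{sob} applied to $T_k(z)$. It gives $|\{E_z>\lambda\}|\le CM^{s/(s-1)}k^{-q}+Mk/\lambda$. Optimizing in $k$, we get $|\{E_z>\lambda\}|\le CM^{N/(N-1)}\lambda^{-1/p_*'}$. The second bound follows, since $|A_j(\xi)|\le E(\xi)^{1/p_j'}$ and $p_j'>p_*'$.
\end{proof}

\begin{lemma}\label{loc}
Let $Q$ be a cube and $z\in\mathcal T$. Suppose that $\int_{Q\cap\{a<z<b\}}E_z\le\Theta(b-a)$ for all $a<b$, and that both $\{z\le0\}$ and $\{z\ge0\}$ meet $Q$ in measure at least $1/\Theta$. Then
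$$|Q\cap\{|z|>k\}|\le Ck^{-q},\qquad|Q\cap\{E_z>\lambda\}|\le C\lambda^{-1/p_*'},$$
where $C$ depends only on $\Theta$, $Q$ and the exponents. In particular, $A_z$ and $|z|^{p_N-1}$ are bounded in $L^{1+\delta}(Q)$ for some $\delta>0$.
\end{lemma}

\begin{proof}
Poincar\'e's inequality for $T_k(z^+)$ gives $|Q\cap\{z>k\}|\le C(1+k)k^{-p_1}$. Given $\eps>0$, we can thus choose $l_0=l_0(\eps,\Theta,Q)$ with $|Q\cap\{z>l_0\}|\le\eps$. Put
$$y=(z-l_0)^+,\qquad a(k)=|Q\cap\{y>k\}|,\qquad M=\sup_{0<k\le k_0}k^qa(k),$$
where $k_0$ is arbitrary. Let $\vartheta_j=(p_j-1)/q\in(0,1)$. For $k\le k_0$ we have $k^{p_j-1}a(k)\le\eps^{1-\vartheta_j}M^{\vartheta_j}$, and so $\int_QT_k(y)^{p_j}\le p_jk\,\eps^{1-\vartheta_j}M^{\vartheta_j}$. We extend $T_k(y)$ by reflections, multiply by a cut-off and use \eqref{sob}:
$$k^Na(k)^{s-1}\le Ck^s\prod_j\big(1+\eps^{1-\vartheta_j}M^{\vartheta_j}\big)^{1/p_j}.$$
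Since $N-s=q(s-1)$ and $\sum_j\vartheta_j/p_j=s-1$, this gives, when $M>0$,
$$1\le C\prod_j\big(M^{-\vartheta_j}+\eps^{1-\vartheta_j}\big)^{1/p_j}.$$
For $\eps$ small, it follows that $M\le C$ independently of $k_0$. The same applies to $-z$. The bound for $E_z$ follows as in Lemma~\ref{glob}.
\end{proof}

The next proof is a De Giorgi iteration below the energy space, in the spirit of \cite{KM}.

\begin{lemma}\label{sup}
Let $z\in\mathcal T$ satisfy $\int_{Q_1}|A_z|\le\Theta$. Suppose that \eqref{C+} holds for $z$, with $\nu=\gamma=0$, for all $a<b$ and all $0\le\zeta\in C_c^\infty(Q_1)$. If $c$ is a median of $z$ on $Q_{3/4}$, then $z\le c+C(\Theta)$ a.e.\ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
We may take $c=0$. Let $Q^i=Q_{1/2+2^{-i-2}}$, $k_i=k_0+2-2^{1-i}$, $y_i=(z-k_i)^+$ and
$$Y_i=\int_{Q^i\cap\{y_i>0\}}\big(1+|A_z|+y_i^{p_N-1}\big).$$
By \eqref{C+} and Lemma~\ref{loc}, $Y_0$ is as small as we wish if $k_0=k_0(\Theta)$ is large. In particular $Y_i\le Y_0\le1$.

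Let $\zeta$ be a cut-off equal to $1$ on $Q^{i+1}$ and supported in a cube halfway between $Q^{i+1}$ and $Q^i$. From \eqref{C+} and the inequality $T_k(y_i)^{p_j}\le k(1+y_i^{p_N-1})$, we get
$$\int E_{\zeta T_k(y_i)}\le CB^ikY_i\qquad\text{for all }k>0 .$$
Here and below, $B>1$ depends only on the exponents. By \eqref{sob},
$$|Q^{i+1}\cap\{y_i>k\}|\le CB^iY_i^{s/(s-1)}k^{-q}.$$
On the layer $Q^{i+1}\cap\{k<y_i\le2k\}$, H\"older's inequality gives
$$\int|\partial_jz|^{p_j-1}\le CB^i\,Y_i^{1+\frac1{(s-1)p_j}}\,k^{\frac{p_j-1-q}{p_j}},\qquad\int\big(1+y_i^{p_N-1}\big)\le CB^i\,Y_i^{\frac s{s-1}}\big(k^{-q}+k^{p_N-1-q}\big).$$
All powers of $k$ are negative. Summing over $k=2^{l-i}$, $l\ge0$, we obtain $Y_{i+1}\le CB^iY_i^{1+\delta}$ for some $\delta>0$. Hence $Y_i\to0$, and $z\le k_0+2$ in $Q_{1/2}$.
\end{proof}

\begin{lemma}\label{comp}
Let $U_n\in\K(\nu_n,\gamma_n)$. Suppose that $\{A_{U_n}\}$ is bounded in $L^1_{\rm loc}(\R^N)$ and that $\{\gamma_n\}$ has locally bounded mass. Let $c_n$ be a median of $U_n$ on $Q_1$.
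\begin{itemize}
\item[(a)] Along a subsequence, $U_n-c_n\to U\in\mathcal T$ and $\nabla U_n\to\nabla U$ a.e., and $A_{U_n}\to A_U$ in $L^1_{\rm loc}$.
\item[(b)] Suppose also that $\gamma_n\to0$ and $\nu_n\rightharpoonup\nu_\infty$ locally. Then $\mathcal AU=\nu_\infty$ in $\mathcal D'(\R^N)$, and $U$ satisfies \eqref{C+} and \eqref{C-} with the measures $\nu_\infty$ and $0$. Moreover, $U$ is locally bounded from below, $\min\{U,M\}$ is a weak supersolution in $\R^N$ for every $M$, and $U$ is a weak solution outside $\supp\nu_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $z_n=U_n-c_n$. By \eqref{C-}, Lemma~\ref{loc} applies to $z_n$ on every cube containing $Q_1$, uniformly in $n$. So a subsequence converges a.e.\ to some $U\in\mathcal T$, and the gradients of the truncations converge weakly.

For the gradients we follow \cite{BM}. We use $\zeta\,h_k(|z_n|)\,T_\delta(T_{2k}(z_n)-T_{2k}(U))$ in \eqref{K1}. The terms in which $T_\delta$ is not differentiated are bounded by $C\delta$. By weak convergence it follows that
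$$\limsup_{n\to\infty}\int_{\{|z_n|<k,\ |U|<k,\ |z_n-U|<\delta\}}D_{z_n,U}\,\zeta\le C\delta .$$
Thus $D_{z_n,U}\to0$ locally in measure, and $\nabla z_n\to\nabla U$ a.e.\ along a subsequence. The fluxes are equi-integrable by Lemma~\ref{loc}, so they converge in $L^1_{\rm loc}$.

(b) The equation follows from \eqref{ren} with $S=1$. The inequalities \eqref{C+} and \eqref{C-} pass to the limit by Fatou's lemma, because $A_U=0$ a.e.\ on each level set of $U$. Lemma~\ref{sup}, rescaled and applied to $-U$, shows that $U$ is locally bounded from below. Applied to $U$, it shows that $U$ is locally bounded outside $\supp\nu_\infty$, and hence a weak solution there.

Finally, use \eqref{ren} with $S(t)=1-T_\eps((t-c_n-M)^+)/\eps$ and drop the term containing $S'\le0$. Letting $n\to\infty$ and then $\eps\to0$, we get $\int_{\{U<M\}}A_U\cdot\nabla\zeta\ge0$ for all $0\le\zeta\in C_c^\infty(\R^N)$.
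\end{proof}

\end{document}
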